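\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\ff}{\mathfrak f}
\newcommand{\hS}{\hat\Sigma}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\title{Chaos and Delocalization for Classical Motion\\ in Bounded Random Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A classical particle moves in a bounded $C^2$ random potential on $\bR^d$, $d\ge2$, which has independent components on all small length scales. We prove that at every sufficiently large energy a single ergodic component fills nearly the whole compactified energy surface. On it all transversal Lyapunov exponents are non-zero, the orbits are unbounded, and the asymptotic velocity vanishes.
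\end{abstract}

\tableofcontents

\section{Introduction}

A fast particle in a disordered medium should move chaotically, forget its initial direction and travel arbitrarily far. For the Hamiltonian $\frac12|p|^2+V(q)$ with a random but frozen potential this is hard to prove, because the particle can return to places whose randomness it has used up.

Knauf and Schumacher \cite{KS13} developed the ergodic theory of such systems. They showed that the asymptotic velocity has a non-random distribution, and asked whether it vanishes at large energies. They also explained why the usual tools fail. Above the supremum of a bounded potential the flow is never Anosov, and in smooth Poisson potentials it is never ergodic. Their ergodicity theorem concerns planar coulombic potentials whose Jacobi metric has negative curvature.

Here we treat bounded potentials, in every dimension $d\ge2$ and without any condition on curvature or invariant cones. They are sums of independent bumps of all dyadic sizes, of regularity $C^s$ with $2<s<5/2$. At every large energy the motion is hyperbolic on most of the energy surface, and we find the asymptotics of the sum of the positive Lyapunov exponents (Theorem~\ref{thm:chaos}). Moreover one ergodic component carries almost all of the measure. On it the particle is delocalized and has asymptotic velocity zero (Theorem~\ref{thm:erg}). The energy and the potential are fixed, and time is infinite.

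Earlier work on fast particles follows the motion for a finite time, which grows as the coupling tends to zero. Momentum diffusion was derived in this way in \cite{KP80,DGL87}, and spatial diffusion in \cite{KR06}. Long but finite times are also reached for the dilute Lorentz gas \cite{LT20} and the mirror model \cite{EGH25}; see \cite{DL26} for a survey of dispersing billiards. The classical potentials with chaotic motion for all times are singular \cite{Kn87} or are built to have an invariant cone field \cite{DL91}. We know of no earlier proof of chaos on most of the energy surface for a bounded random potential without such a structure.

Without cones, positivity of Lyapunov exponents is a well-known difficulty of conservative dynamics, since expansion gained during one stretch of time may be undone during the next. For $C^1$-generic area preserving maps which are not Anosov, the exponents vanish \cite{Bo02}. They can be made positive by a special small perturbation \cite{BT19}, or by noise that is renewed at every step \cite{BXY17}.

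Our randomness is not renewed. However, if an orbit of length $T$ stays a distance $\rho$ away from itself in phase space, then some of the bumps of size somewhat below $\rho$ are met only once, and these act as noise. We show that typically $\log(1/\rho)\le T^\vartheta$ with $\vartheta<1$. Noise of that size is tiny, but it suffices to prevent the cancellation of exponential growth. The induction over close returns is modelled on that of Kaloshin and Hunt \cite{KH07}. Deducing exponents from almost additivity under doubling is familiar from linear cocycles \cite{GS01}.

Section~\ref{sec:model} contains the model and the two theorems. Section~\ref{sec:kick} describes the effect of the small bumps on an isolated piece of orbit, and Section~\ref{sec:enc} uses this to control close returns and cancellation. The stochastic flow which governs short times is studied in Section~\ref{sec:limit}. Theorem~\ref{thm:chaos} is proved in Section~\ref{sec:hyp}. In Section~\ref{sec:steer} we guide unstable manifolds through the medium by a percolation argument, and Section~\ref{sec:erg} completes the proof of Theorem~\ref{thm:erg}.

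\section{The Model and the Results}\label{sec:model}

Let $d\ge2$ and $2<s<5/2$, and set $m:=d-1$ and $\eta:=s-2$. Let $W\not\equiv0$ be a smooth radial function supported in the unit ball of $\bR^d$. The random potential is
\begin{equation}\label{V}
V_\omega(q):=\sum_{j\ge0}V_j(q),\qquad
V_j(q):=2^{-sj}\sum_{k\in\bZ^d}a_{j,k}\,W(2^jq-k-\zeta_{j,k}).
\end{equation}
All variables are independent. The displacements $\zeta_{j,k}$ are uniform in $[0,1]^d$. The amplitudes $a_{j,k}\in[-1,1]$ have mean zero and a common density whose square root lies in $H^1(\bR)$, for example $\cos^2(\pi a/2)$.

We write $(\Omega,\beta)$ for the compact product probability space, and call the terms of $V_j$ the \emph{bumps of level $j$}. The variables with index $(j,k)$ \emph{lie inside} a subset of $\bR^d$ if it contains the cube $2^{-j}(k+[-1,2]^d)$. Since
\begin{equation}\label{holder}
\sum\nolimits_{j}2^{-\eta j}\min(1,2^jh)\le Ch^\eta\qquad(h>0),
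\end{equation}
the potentials are uniformly bounded in $C^{2,\eta}$, even if amplitudes in $[-2,2]$ are allowed.

Throughout, the energy $E$ is large, and constants $c,C$ do not depend on it. We identify the energy surface with $\Sigma:=\bR^d\times S^{d-1}$, with points $x=(q,v)$, and parametrize orbits by euclidean arclength. With $n_\omega:=\sqrt{1-V_\omega/E}$, the flow $\Phi^t$ is then given by
\[
\dot q=v,\qquad \dot v=\nabla\log n_\omega-\langle v,\nabla\log n_\omega\rangle v .
\]
Orbits have curvature at most $C/E$.

The lattice $\bZ^d$ acts on $\Omega\times\Sigma$ by translating potential and particle together. As in \cite{KS13} we pass to the \emph{finite factor}, the compact space
\[
\hS:=(\Omega\times\Sigma)/\bZ^d .
\]
The flow on $\hS$ preserves the probability measure $\mu$ proportional to $n_\omega^m\,d\beta\,dq\,dv$. The physical speed is $\sqrt{2E}\,n_\omega$. So the Hamiltonian flow has the same invariant sets, and its normalized Liouville measure has density $1+\cO(1/E)$ with respect to $\mu$.

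Let $D^T(x)$ be the derivative of the Poincar\'e map between the sections perpendicular to the orbit at $x$ and at $\Phi^Tx$. It is a symplectic $2m\times2m$ matrix. Its Lyapunov exponents are $\pm\lambda_i$, with $\lambda_1\ge\dots\ge\lambda_m\ge0$.

\begin{theorem}\label{thm:chaos}
There are numbers $\chi_1>\dots>\chi_m>0$, with sum $\chi$, such that as $E\to\infty$
\[
\int\bigl|E^{2/3}(\lambda_1+\dots+\lambda_m)-\chi\bigr|\,d\mu\to0,
\]
and $\mu(E^{2/3}\lambda_m\ge\chi_m-\delta)\to1$ for every $\delta>0$.
\end{theorem}

\begin{theorem}\label{thm:erg}
For every $\delta>0$ there is an $E_0$ with the following property. For each $E\ge E_0$ there is an invariant set $\cE\subseteq\hS$ with $\mu(\cE)\ge1-\delta$ on which the flow is ergodic. For almost every point of $\cE$
\begin{itemize}
\item all transversal Lyapunov exponents are non-zero,
\item the orbit is unbounded in $\bR^d$ in both directions of time,
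\item the asymptotic velocity $\lim_{t\to\pm\infty}q(t)/t$ is zero.
\end{itemize}
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item Grouping the bumps by unit cells shows that \eqref{V} is a lattice potential with independent, compactly supported $C^2$ single site potentials. Unlike in \cite{KS13}, these range over an infinite set.
\item By the ergodic theorem for $\bZ^d$, for almost every fixed $\omega$ the initial conditions in $\cE$ have density $\mu(\cE)$ in large boxes.
\item In physical time the sum of the positive exponents is asymptotic to $\sqrt2\,\chi E^{-1/6}$.
\item We prove neither a central limit theorem for $q(t)$ nor that $\mu(\cE)=1$. The bound $s<5/2$ is essential for Proposition~\ref{prop:enc}, so $C^\infty$ potentials are not covered.
\end{enumerate}
\end{remarks}

\section{Perturbing an Isolated Arc}\label{sec:kick}

Fix $x=(q,e)\in\Sigma$ and write positions as $q+ze+y$ with $y\perp e$. Let $p$ be the component of $n_\omega v$ perpendicular to $e$. With $z$ as time, the motion has the Hamiltonian $-w$, where $w:=\sqrt{1-V/E-|p|^2}$:
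\begin{equation}\label{parax}
\frac{dy}{dz}=\frac pw,\qquad \frac{dp}{dz}=-\frac{\nabla_yV}{2Ew}.
\end{equation}
Set $\hat W(b):=\int W(z,b)\,dz$ for $b\in\bR^m$. This function is radial, and it is not zero, since its Fourier transform is a restriction of that of $W$. By symmetry,
\begin{equation}\label{ids}
\int\nabla\hat W\otimes\nabla\hat W=c_1\Id,\qquad
\int\Delta\hat W\,\nabla\hat W=0,\qquad
\int\Delta\hat W\,\nabla^2\hat W=c_2\Id
\end{equation}
with $c_1,c_2>0$.

Let $r=2^{-j}$ be small, $r^{1-\eta}\le\ell\le1$, $N:=\ell/r$ and $0<\delta\le1$. We shall shift about $N$ amplitudes of level $j$ along the arc $0\le z\le\ell$. Let $\bar y(z)$ be the orbit of $x$ in the potential $V-V_j$. Denote the centres of the bumps of level $j$ by $(z_k,y_k)$, and set $b_k:=(\bar y(z_k)-y_k)/r$. Call such a bump \emph{selected} if $\ell/3\le z_k\le2\ell/3$ and $|b_k|\le1$.

For $\theta=(\theta_0,\theta_1,\theta_2)\in[-1,1]^{1+m+m}$ let
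\[
\varphi_\theta(\sigma,b):=\theta_0\,\Delta\hat W(b)+\langle\theta_1+\sigma\theta_2,\nabla\hat W(b)\rangle .
\]
The configuration $\omega_\theta$ arises from $\omega$ by adding $\delta N^{-1/2}\varphi_\theta(z_k/\ell,b_k)$ to the amplitude of each selected bump. For $\omega_\theta$, let $\xi(\theta):=(y(\ell),p(\ell))$ be the exit point of the orbit of $x$. Let $G(\theta)$ be the linearized flow of \eqref{parax} along it, from $z=0$ to $z=\ell$.

\begin{lemma}\label{lem:kick}
Let $\theta$ be uniformly distributed. Then (a) holds, and (b), (c) hold for all $\omega$ outside a set of measure $C/N$.
\begin{itemize}
\item[(a)] The law of $\omega_\theta$ is within $C\delta$ of $\beta$ in total variation.
\item[(b)] The exit point has density at most $C\bigl(E/(\delta\ell r^{s-1/2})\bigr)^{2m}$.
\item[(c)] Let $\ell=r^{1-\eta}$ and $\delta=r^{\eta/2}$. Let $U$ be a lagrangian plane and $\xi\mapsto S(\xi)$ a measurable field of lagrangian planes. Then the smallest angle between $G(\theta)U$ and $S(\xi(\theta))$ exceeds $r^4/E$ with probability at least $1-C\delta$.
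\end{itemize}
\end{lemma}

\begin{proof}
$\bullet$ The shifts do not depend on the amplitudes of level $j$, and their squares sum to at most $C\delta^2$. Shifting one amplitude by $t$ has Hellinger affinity at least $1-Ct^2$. Affinities multiply, which proves (a).

$\bullet$ Fix a small constant $\gamma>0$, and let $E$ be large and $r$ small depending on $\gamma$. The centres of level $j$ are independent of each other and of $\bar y$, and they have constant intensity $r^{-d}$. For bounded $g$, Chebyshev's inequality therefore gives
\[
\Bigl|\frac1N\sum_{k\text{ selected}}g(z_k/\ell,b_k)-\int_{1/3}^{2/3}\!\!\int_{|b|\le1}g\,db\,d\sigma\Bigr|\le\gamma
\]
outside a set of measure $C/N$. We use this for finitely many $g$.

For every $\theta'$ the orbit $y_{\theta'}$ of $x$ has slope $\cO(1/E)$ and stays within $Cr^{s-1}/E$ of $\bar y$. Set $h_\theta:=V_{\omega_\theta}-V_\omega$, so that $|\nabla^ih_\theta|\le C\delta N^{-1/2}r^{s-i}|\theta|$. Integrating bump by bump we get, for $i=1,2$ and $l=0,1,2$,
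\begin{multline}\label{moments}
\int_0^1\sigma^l\,\nabla_y^ih_\theta\bigl(\ell\sigma,y_{\theta'}(\ell\sigma)\bigr)\,d\sigma\\
=\delta N^{-1/2}r^{s-i}\Bigl(\int_{1/3}^{2/3}\!\!\int\sigma^l\varphi_\theta\,\nabla^i\hat W\,db\,d\sigma+\cO(\gamma|\theta|)\Bigr).
\end{multline}

$\bullet$ Use the time $\sigma=z/\ell$ and the coordinates $(y/\ell,p)$. In them the linearized flow is $\left(\begin{smallmatrix}\Id&\sigma\Id\\0&\Id\end{smallmatrix}\right)+\cO(1/E)$. Put $\kappa:=\delta\ell^{1/2}r^{s-1/2}/E$. Variation of constants, \eqref{moments} and \eqref{ids} show that the derivative of the exit point with respect to $\theta$ is everywhere within $C\gamma\kappa$ of the linear map
\[
\theta\mapsto-\frac{c_1\kappa}2\int_{1/3}^{2/3}\bigl((1-\sigma)(\theta_1+\sigma\theta_2),\ \theta_1+\sigma\theta_2\bigr)\,d\sigma .
\]
This map is invertible in $(\theta_1,\theta_2)$. So for fixed $\theta_0$ the map $(\theta_1,\theta_2)\mapsto\xi(\theta)$ is injective. Its Jacobian in the original coordinates is comparable to $(\kappa^2\ell)^m$, which proves (b). Also, all exit points lie in a set of volume $C(\kappa^2\ell)^m$, and
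\begin{equation}\label{fibre}
\xi(\theta)=\xi(\theta')\quad\Longrightarrow\quad
|\theta_1-\theta_1'|+|\theta_2-\theta_2'|\le C\gamma\,|\theta_0-\theta_0'| .
\end{equation}

$\bullet$ In case (c) we have $\delta N^{-1/2}=r^\eta$ and $\kappa=r^s/E$. Two of the orbits differ by $\cO(r^3)$ in $y$ and by $\cO(r^s/E)$ in $p$. Let $\mathcal H_\theta(\sigma)$ be the Hessian of the Hamiltonian along the orbit, in the scaled coordinates. It is the sum of the block $\ell^2\nabla_y^2V/(2Ew)$ and a smooth function of $(p,V/E,\ell\nabla_yV/E)$. As $\nabla^2V$ is $\eta$-H\"older and $\ell^2r^{3\eta}=r^s$,
\[
\mathcal H_{\theta'}-\mathcal H_\theta=
\begin{pmatrix}\ell^2\nabla_y^2h_{\theta'-\theta}/(2Ew)&0\\0&0\end{pmatrix}+\cO(r^s/E).
\]
This difference is the rate of change of the symplectic product $[\cdot,\cdot]$ of solutions of the two linearized equations.

Let $\xi(\theta)=\xi(\theta')$ and $|\theta_0-\theta_0'|\ge\delta$, and let $f,f'\in U$ be unit vectors, so that $[f,f']=0$. Then \eqref{moments} and \eqref{fibre} give
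\begin{equation}\label{twist}
[G(\theta)f,G(\theta')f']=\pm\frac{c_2r^2}{2E}(\theta_0'-\theta_0)\bigl(Q(f,f')+\cO(\gamma)\bigr),
\end{equation}
where $Q(f,f'):=\int_{1/3}^{2/3}\langle f_1+\sigma f_2,f_1'+\sigma f_2'\rangle\,d\sigma$ is positive definite.

$\bullet$ Suppose that $m+1$ parameters with the same exit point $\xi$ violate the angle bound, and that their $\theta_0$-components are $\delta$-separated. Scaling changes angles by a factor of at most $C/\ell$. So for each of them some unit vector $f^{(i)}\in U$ is mapped to within $Cr^3/E$ of the lagrangian plane $S(\xi)$. The left side of \eqref{twist} is then $\cO(r^3/E)$, and hence $|Q(f^{(i)},f^{(i')})|\le C\gamma$ for $i\ne i'$. For small $\gamma$ this contradicts $\dim U=m$.

Thus for every $\xi$ the bad values of $\theta_0$ have measure at most $2m\delta$. Changing variables from $\theta$ to $(\theta_0,\xi)$ proves (c).
\end{proof}

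\begin{defi}
The point $(\omega,x)$ is \emph{$(T,\ell,r)$-isolated} if $|q(a)-q(b)|>4r$ whenever $0\le a\le\ell$ and $2\le|b|\le T$.
\end{defi}

\begin{remark}[Use of Isolation]\label{rem:iso}
Let $V^\circ$ be the potential without the selected bumps. It does not depend on $\theta$. The selected bumps lie within $4r$ of the arc $q([0,\ell])$. So if $(\omega_\theta,x)$ is isolated, then during $[-T,0]$ its orbit is the $V^\circ$-orbit of $x$. From the exit until time $T$ it is the $V^\circ$-orbit of $\xi(\theta)$.
\end{remark}

\section{Close Encounters and Cancellation}\label{sec:enc}

Two times $a,b$ with $|a-b|\ge1$ form a \emph{$\rho$-encounter} if
\[
|q(a)-q(b)|+\min\nolimits_\pm|v(a)\pm v(b)|<\rho .
\]
So an orbit may also meet its own time reversal. Transversal crossings are not encounters, and they do not prevent isolation:

\begin{lemma}\label{lem:iso}
Let $T\ge10$, $\rho\le1$, $\ell=1/\lceil10T\rceil$ and $r\le c\rho\ell$. Suppose that no time in $[0,1]$ has a $\rho$-encounter with a time in $[-T,T+1]$. Then $\Phi^{i\ell}x$ is $(T,\ell,r)$-isolated for some integer $0\le i<1/\ell$.
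\end{lemma}

\begin{proof}
Cut $[-T,-1]\cup[2,T+1]$ into at most $2T$ intervals of length at most one. It is enough to show that, for each of them, the times $a\in[0,1]$ at which $q(a)$ is within $4r$ of the corresponding arc form a set of diameter at most $Cr/\rho<\ell$. Indeed, at most $4T$ values of $i$ are then excluded.

Let the pairs of times $(a,b)$ and $(a+\sigma,b+\sigma')$ both have spatial distance at most $4r$, where $\sigma\ge Cr$. The two chords are almost parallel. After reversing the second arc if necessary, we have $\sigma'>0$ and $\rho/2\le\gamma:=|v(a)-v(b)|\le1/10$. Both arcs solve the equation of motion, so by Gronwall's inequality
\[
q(a+\sigma)-q(b+\sigma)=\sigma\bigl(v(a)-v(b)\bigr)+\cO(r+\sigma\gamma/E).
\]
The left side is within $4r$ of the chord $q(b+\sigma')-q(b+\sigma)$, which is almost parallel to $v(b)$. But $v(a)-v(b)$ is almost perpendicular to $v(b)$. Hence $\sigma\gamma\le Cr$.
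\end{proof}

Let $d_T(\omega,x)$ be the least $u\ge0$ such that $[0,T]$ contains no $e^{-u}$-encounter.

\begin{proposition}\label{prop:enc}
There is a $\vartheta<1$ with $\int d_T\,d\mu\le C+C(T/E)^\vartheta\log T$ for all $T\ge2$.
\end{proposition}

\begin{proof}
$\bullet$ The curvature bound gives $d_T\le1$ for $T\le T_0:=cE$. Since $s<5/2$, we can fix $\gamma\in(0,\eta]$ with
\[
K:=s-\tfrac12+2\gamma<2 .
\]
We claim that for $T\ge T_0$ and $u\ge1$
\begin{equation}\label{rec}
\mu(d_{2T-10}>Ku)\le T^C\bigl(\mu(d_T>u)+e^{-\gamma u}\bigr).
\end{equation}
Set $T_{k+1}:=2T_k-10$. Iterating \eqref{rec} yields $\mu(d_{T_k}>K^ku)\le(2T_k^C)^ke^{-\gamma u}$. So $\int d_{T_k}\,d\mu\le CkK^k\log T_k$ for $k\ge1$. As $T_k$ is comparable to $2^kE$, the proposition follows for any $\vartheta\in(\log_2K,1)$.

$\bullet$ In proving \eqref{rec} we may assume that $u$ exceeds a large multiple of $\log T$. Put $T':=T-3$, $\ell:=1/\lceil10T'\rceil$ and $\delta:=r^\gamma$, where $r$ is the largest power of $2$ not exceeding $c\,e^{-u}\ell$.

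Suppose that $a<b$ is an $e^{-Ku}$-encounter in $[0,2T-10]$, while $d_T\circ\Phi^n\le u$ for all integers $|n|\le2T$. Then $b-a>T-1$. Lemma~\ref{lem:iso} applies, with $T'$ in place of $T$, at an integer time nearest to $(a+b)/2$. So at one of $CT^2$ prescribed times the orbit is in the set
\begin{multline*}
A:=\{\text{$(T',\ell,r)$-isolated points which have an $e^{-Ku}$-encounter}\\
\text{between $[-T',0]$ and $[2,T']$}\}.
\end{multline*}
By invariance of $\mu$ it remains to show, for fixed $x$, that $\beta(\{\omega:(\omega,x)\in A\})\le T^Ce^{-\gamma u}$.

$\bullet$ Replace $\omega$ by $\omega_\theta$. Consider the $V^\circ$-orbit of $x$ during $[-T,1]$ together with its time reversal, and let $\mathcal N\subseteq\Sigma$ be their $Ce^{-Ku}$-neighbourhood. It has volume at most $CTe^{-2mKu}$.

If $(\omega_\theta,x)\in A$, then by Remark~\ref{rem:iso} the $V^\circ$-orbit of $\xi(\theta)$ spends a unit of time in $\mathcal N$ before time $T$. The $V^\circ$-flow preserves measure, and during time $T$ an orbit crosses the patch $|y|,|p|\le1/2$ of the exit section at most $CT$ times. So these exit points lie in a set of volume $CT^2e^{-2mKu}$ which does not depend on $\theta$. By Lemma~\ref{lem:kick}(a),(b) the probability in question is at most
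\[
C\delta+\frac CN+CT^2\Bigl(\frac{E\,e^{-Ku}}{\ell\,r^{K-\gamma}}\Bigr)^{2m}\le T^Ce^{-\gamma u}.\qedhere
\]
\end{proof}

For a symplectic matrix $B$, let $s_1\ge\dots\ge s_m\ge1$ be its $m$ largest singular values, and let $\|B\|_\wedge$ be their product. Let $U(B)$ be a lagrangian plane spanned by $m$ longest axes of the image of the unit ball. We write $\det(B|U)$ for the factor by which $B$ expands volume on a plane $U$. Set
\[
\Lambda(T):=\int\log\|D^T\|_\wedge\,d\mu .
\]

\begin{proposition}[No Cancellation]\label{prop:cancel}
For $E^{1/2}\le T\le E$,
\[
\int(\lambda_1+\dots+\lambda_m)\,d\mu\ \ge\ \frac{\Lambda(T)-C\log E}{T}.
\]
\end{proposition}

\begin{proof}
$\bullet$ The left side is $\lim_k\Lambda(2^kT)/(2^kT)$. So, by summation over $k$, it suffices to show for all $T\ge E^{1/2}$ that
\begin{equation}\label{doubling}
2\Lambda(T)-\Lambda(2T)\le C\bigl(1+(T/E)^\vartheta\bigr)\log T .
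\end{equation}
The left side of \eqref{doubling} is the integral of the loss
\[
\mathcal L(x):=\log\frac{\|D^T(x)\|_\wedge\,\|D^T(\Phi^{-T}x)\|_\wedge}{\|D^{2T}(\Phi^{-T}x)\|_\wedge}\ \ge0 ,
\]
which changes by at most $C$ along an orbit piece of length one.

$\bullet$ Let $r\le1/T$, $\ell=r^{1-\eta}$ and $\delta=r^{\eta/2}$, and suppose that $(\omega_\theta,x)$ is $(T,\ell,r)$-isolated. By Remark~\ref{rem:iso}, up to a bounded factor $D^{2T}(\Phi^{-T}x)$ equals $B_+G(\theta)B_-$. Here $B_-$ is independent of $\theta$, and $B_+$ depends on $\theta$ only through $\xi(\theta)$. If $\psi$ is the smallest angle between $G(\theta)U(B_-)$ and $U(B_+^{-1})$, then
\[
\|B_+G(\theta)B_-\|_\wedge\ge c\,(\sin\psi)^m\,\|B_+\|_\wedge\|B_-\|_\wedge .
\]
By Lemma~\ref{lem:kick}(a),(c), the isolated points with $\mathcal L>C\log(1/r)$ have measure at most $Cr^{\eta/2}$.

$\bullet$ For $u\ge C\log T$ apply Lemma~\ref{lem:iso} with $\rho=e^{-u}$ and $r$ comparable to $e^{-u}/T$. Isolation persists when $\ell$ is decreased to $r^{1-\eta}$. Therefore
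\[
\mu(\mathcal L>Cu)\le\mu(d_{2T+1}>u)+CTe^{-\eta u/2}.
\]
Integration over $u$ and Proposition~\ref{prop:enc} give \eqref{doubling}.
\end{proof}

\section{The High Energy Limit}\label{sec:limit}

Put $\ve:=E^{-1/3}$. Neighbouring orbits separate over distances of order $\ve^{-2}$, a scaling known from the theory of random caustics \cite{Wh84}. In \eqref{parax} we therefore set $t:=\ve^2z$ and $u:=\ve^{-2}p$, and obtain
\begin{equation}\label{scaled}
\dot y=\frac uw,\qquad \dot u=-\frac{\nabla_yV(\ve^{-2}t,y)}{2\ve w},\qquad w=\sqrt{1-\ve^3V-\ve^4|u|^2}.
\end{equation}
We call $\xi=(y,u)\in X:=\bR^{2m}$ the \emph{chart at $x$} of the section $z=0$. It involves a choice of orthonormal basis, which we make measurably in the direction of $x$. For $x=(q,v)$ write $x+t:=(q+t\ve^{-2}v,v)$. The flow $F_t=F_t^x$ of \eqref{scaled} maps the chart at $x$ symplectically to the chart at $x+t$. For bounded times and initial points one has $|y|,|u|\le C/\ve$.

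\begin{remark}[Layers]\label{rem:layer}
For $|u|\le C/\ve$ the vector field \eqref{scaled} is $\cO(1/\ve)$ in $C^{1,\eta}$, and a layer of bounded thickness is crossed in time $\cO(\ve^2)$. This has two deterministic consequences.
\begin{itemize}
\item[(a)] Change the variables in any way that affects the orbits only within a bounded distance of the initial and final sections. Then $F_t$ is composed on both sides with maps that are $\cO(\ve)$-close to the identity in $C^{1,\eta}$.
\item[(b)] Let $x'=(q',v')$ satisfy $|\langle q'-q,v\rangle|\le C$, $|q'-q|\le C/\ve$ and $|v'-v|\le C\ve$. On $|y|,|u|\le C/\ve$, the passage along orbits from the chart at $x$ to the chart at $x'$ is $\cO(\ve)$-close in $C^{1,\eta}$ to a translation followed by a change of orthonormal basis. This applies in particular to the pair $x+t$ and $\Phi^{t/\ve^2}x$.
\end{itemize}
\end{remark}

Because the displacements are uniform, the covariance of $V$ is invariant under all euclidean motions. Integrating the covariance of $\frac12\nabla_yV$ over $z$ gives the compactly supported $C^3$ matrix function
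\[
\Gamma(y):=-\tfrac14\,\bE(a_{0,0}^2)\,\nabla^2\sum\nolimits_j2^{-(2s+1)j}(\hat W*\hat W)(2^jy).
\]
Let $\mathsf B(t,y)$ be the centred gaussian field with covariance $\min(t,t')\,\Gamma(y-y')$. Let $\phi_t$ be the stochastic flow on $X$ of
\begin{equation}\label{limit}
dy=u\,dt,\qquad du=\mathsf B(dt,y).
\end{equation}
It consists of $C^{1,\alpha}$ diffeomorphisms, where $\alpha:=\eta/2$ \cite[Section 4.6]{Ku90}. Its law is invariant under Galilei transformations.

\begin{proposition}\label{prop:limit}
Let $\tau>0$ and let $B\subseteq X$ be a ball. As $E\to\infty$, the flow $F^x$ converges in law to $\phi$ in $C([0,\tau],C^1(B))$, uniformly in $x$. All moments of $\sup_{t\le\tau}\|F_t^x\|_{C^{1,\alpha}(B)}$ stay bounded.
\end{proposition}

\begin{proof}
$\bullet$ For $|u|\le C/\ve$, replacing $w$ by $1$ changes \eqref{scaled} by $\cO(\ve)$ in $C^{1,\eta}$. Up to such a term, an orbit $\xi$ and its derivative $\Xi=(Y,Z)$ with respect to the initial point satisfy
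\[
(\dot y,\dot Y)=(u,Z),\qquad(\dot u,\dot Z)=-\frac1{2\ve}\sum\nolimits_j\bigl(\nabla_yV_j,\ \nabla_y^2V_j\,Y\bigr).
\]
In the $j$-th term replace $(y,Y)$ by its value at time $(t-5\cdot2^{-j}\ve^2)_+$. The error is at most
\begin{equation}\label{delay}
C\,2^{-\eta j}\,\ve(1+|u|)\,(1+|\Xi|),
\end{equation}
and $\ve(1+|u|)$ is bounded.

Cut time into intervals of length $2^{-j}\ve^2$. The amplitudes of level $j$ which act during one interval have mean zero and are independent of the delayed values. Condition on the other levels and on all displacements. Then the integrals of the $j$-th term over every fourth interval are martingale differences. By Burkholder's inequality its integral up to time $t$ has $L^k$ norm at most
\[
C\,2^{-(\eta+1/2)j}\Bigl(\int_0^t\bigl\|1+|\Xi|\bigr\|_{k}^2\,dt'\Bigr)^{1/2}\qquad(k\ge2).
\]
Summation over $j$ and Gronwall's inequality bound all moments of $\sup_t|\xi|$ and $\sup_t|\Xi|$. Increments over a time $h$ are $\cO(h^{1/2})$ in every $L^k$.

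$\bullet$ It follows that two orbits satisfy $\|\sup_t|\xi-\xi'|\,\|_k\le C|\xi_0-\xi_0'|$. Apply the same decomposition to $\Xi-\Xi'$. In both estimates the factor $1+|\Xi|$ is replaced by
\[
|\Xi-\Xi'|+\bigl(\min(1,2^j|\xi-\xi'|)+|\xi-\xi'|\bigr)\,|\Xi| .
\]
By \eqref{holder} we get $\|\sup_t|\Xi-\Xi'|\,\|_k\le C|\xi_0-\xi_0'|^\eta$. Kolmogorov's criterion gives the moment bounds and tightness.

$\bullet$ To identify the limit, follow finitely many orbits. The errors \eqref{delay} tend to zero. On a short time interval of length $h$, freeze $y$ at its initial value in the equation for $u$. By the martingale estimate this costs $\cO(h^{3/2})+o(1)$ in $L^2$. The frozen integrals are sums of independent terms of size $\cO(\ve)$, and up to a layer they are independent of the past. They converge to gaussian vectors with covariances $h\,\Gamma(y-y')$. So every limit is approximated by the Euler scheme of \eqref{limit}, whose coefficients are Lipschitz.
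\end{proof}

In particular $\phi_t$ is symplectic. Its derivative along an orbit solves $dY=Z\,dt$, $dZ=dS\,Y$, where $S$ is a Brownian motion in the symmetric matrices. This Brownian motion is non-degenerate, since no non-zero differential operator with constant coefficients annihilates the compactly supported function $\hat W$. The noise matrices and their brackets with the drift generate the symplectic Lie algebra. So $D\phi_1(0)$ has a density, by H\"ormander's theorem.

The theory of products of independent symplectic matrices \cite[Part A, Chapters III and IV]{BL85} now gives the following.
\begin{itemize}
\item[(L1)] The exponents of $D\phi_t(0)$ are $\pm\chi_i$ with $\chi_1>\dots>\chi_m>0$. These are the constants of Theorem~\ref{thm:chaos}.
\item[(L2)] $\tau^{-1}\bE\log\det(D\phi_\tau(0)|U)\to\chi$, uniformly in lagrangian $U$.
\item[(L3)] Each fixed lagrangian $U$ is almost surely transversal to the stable space. By compactness the angle is bounded below in probability, uniformly in $U$.
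\end{itemize}

\begin{lemma}\label{lem:spread}
Let $\xi$ be uniformly distributed in a ball, and let $(y,u)$ be its $\phi$-orbit. Given $\phi$, consider the distribution of the path $\tau^{-1/2}(u(\tau t)-u(0))$, $0\le t\le1$. As $\tau\to\infty$ it converges weakly, in probability, to Wiener measure with covariance $\Gamma(0)$. The convergence is uniform in the centre of the ball.
\end{lemma}

\begin{proof}
Uniformity follows from Galilei invariance. By a second moment argument it suffices to show that the paths of two independently chosen points become independent. Each is a Brownian motion, and their covariation is $\tau^{-1}\int_0^{\tau t}\Gamma(\bar y)\,dt'$, where $(\bar y,\bar u)$ denotes the difference of the two orbits. So we show that $\bar y$ spends a vanishing fraction of time in $\operatorname{supp}\Gamma$.

The difference is a Markov process which preserves Lebesgue measure, and its initial density is bounded. By the mean ergodic theorem the time averages of its densities converge in $L^2$ to an invariant integrable density. Suppose this is not zero. In the resulting stationary process $\bar u(t)-\bar u(0)$ is tight and has fourth moment $\cO(t^2)$. So its second moment is $o(t)$. But that moment equals $2t\,\bE\operatorname{tr}(\Gamma(0)-\Gamma(\bar y))$, and the trace is positive for $\bar y\ne0$, a contradiction.

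Hence the fraction of time spent in any bounded subset of $X$ tends to zero. In a unit time interval that starts with $|\bar u|\ge M$, the expected time with $\bar y\in\operatorname{supp}\Gamma$ is at most $C/M$. Let $M\to\infty$.
\end{proof}

\section{Hyperbolicity}\label{sec:hyp}

Let $f_n$, $n\in\bZ$, be the Poincar\'e map from the chart at $\Phi^{n/\ve^2}x$ to the chart at $\Phi^{(n+1)/\ve^2}x$, restricted to the unit ball. Under $\mu$ this is a stationary sequence of symplectic maps fixing $0$. Let $A_n^k$ be the derivative at $0$ of the composition of $k$ steps starting at step $n$, and let $A^k:=A_0^k$.

By Proposition~\ref{prop:limit} and Remark~\ref{rem:layer}, the moments of $\|f_n\|_{C^{1,\alpha}}$ are bounded uniformly in $E$. For fixed $k$ the singular values of $A^k$ converge in law to those of $D\phi_k(0)$.

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
$\bullet$ Set $L_i:=\ve^{-2}(\lambda_1+\dots+\lambda_i)$. By subadditivity, $L_i$ is at most the conditional expectation of $k^{-1}\log(s_1\cdots s_i)(A^k)$ given the invariant sets. Letting first $E$ and then $k$ tend to infinity, we obtain
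\begin{equation}\label{upper}
\int(L_i-\chi_1-\dots-\chi_i)_+\,d\mu\to0 .
\end{equation}

$\bullet$ Given $\delta>0$, fix an integer $\tau$ for which the quantity in (L2) exceeds $\chi-\delta$ for all $U$. Let $n:=\lceil\log^2E\rceil$ and $T:=n\tau\ve^{-2}$. Up to time $T$ the direction changes by $o(1)$, so the orbit keeps advancing along its initial direction.

Fix $x$ and a lagrangian $U$. Then $\log\det(A^{n\tau}|U)$ is the sum of the $n$ terms $\log\det(A_{i\tau}^\tau|A^{i\tau}U)$. Reveal the variables in unit layers as the orbit advances. At the start of a term, the point and the plane are known, and the revealed variables affect that term only in an initial layer. By Proposition~\ref{prop:limit} and Remark~\ref{rem:layer}, its conditional expectation is at least $(\chi-2\delta)\tau$ for large $E$.

The matrices $A^{n\tau}$ and $D^T$ are conjugate by the scaling $u=\ve^{-2}p$. Hence $\Lambda(T)\ge(\chi-3\delta)n\tau-C\log E$. Since $\log E=o(n)$, Proposition~\ref{prop:cancel} gives $\liminf\int L_m\,d\mu\ge\chi-3\delta$.

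$\bullet$ Together with \eqref{upper} this shows that $L_m\to\chi$ in $L^1$. The second assertion follows from $\ve^{-2}\lambda_m=L_m-L_{m-1}$ and \eqref{upper}.
\end{proof}

We also need invariant manifolds whose size in the charts does not depend on $E$. Let $\chi_0:=\chi_m/2$, and let $\epsilon_0>0$ be sufficiently small in terms of $\alpha$ and $\chi_0$.

\begin{defi}
A sequence $(f_n)$, or the corresponding point of $\hS$, is \emph{$R$-regular} if there are invariant splittings $X=E_n^u\oplus E_n^s$ such that for all $n\in\bZ$ and $k\ge0$ the numbers
\[
\|f_n\|_{C^{1,\alpha}},\qquad 1/\angle(E^u_n,E^s_n),\qquad
e^{\chi_0k}\|A_n^k|E_n^s\|,\qquad e^{\chi_0k}\|A_n^{-k}|E_n^u\|
\]
are at most $Re^{\epsilon_0|n|}$.
\end{defi}

\begin{proposition}\label{prop:reg}
For every $\delta>0$ there is an $R$ such that, for all large $E$, the $R$-regular points have measure at least $1-\delta$.
\end{proposition}

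\begin{proof}
We work on the invariant set $\{\lambda_m>0\}$, whose measure tends to one, with the Oseledets splitting. For an integer $N$ set
\begin{align*}
\Delta^u&:=\log\|A^N\|_\wedge-\log\det(A^N|E^u),\\
\Delta^s&:=\log\|A^N\|_\wedge+\log\det(A^N|E^s),\\
\psi&:=\Delta^u+\Delta^s+|\log s_m(A^N)-N\chi_m| .
\end{align*}
The functions $\Delta^u$ and $\Delta^s$ are non-negative, and each has the same integral as $\log\|A^N\|_\wedge-NL_m$. Let $\gamma>0$ be small. By Theorem~\ref{thm:chaos} we can fix a large $N$ such that $\int\psi\,d\mu\le\gamma^2N$ for all large $E$. By the maximal ergodic theorem, outside a set of measure $2\gamma$,
\begin{equation}\label{max}
\sum\nolimits_{|i|<n}\psi\circ\Phi^{iN/\ve^2}\le2\gamma Nn\qquad(n\ge1).
\end{equation}
By the moment bounds there is an $R_1$ such that, outside a further set of measure $\gamma$, we have $\|f_n\|_{C^{1,\alpha}}\le R_1e^{\gamma|n|/N}$ for all $n$.

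Volumes of dimension $m-1$ grow at most by the factor $s_1\cdots s_{m-1}$. So $A^N$ expands every vector of $E^u$ at least by $s_me^{-\Delta^u}\ge e^{N\chi_m-\psi}$. In the same way it contracts $E^s$ at least by that factor. At time $0$, where $\psi\le2\gamma N$, this gives $\angle(E^u,E^s)\ge c/\|A^N\|$.

Consider the volume spanned by orthonormal bases of $E^u$ and $E^s$. It lies between the sine of their angle and the $m$-th power of that sine. As $\det A^N=1$, its logarithm changes by at most $\psi$ in $N$ steps.

For small $\gamma$, \eqref{max} now gives all the required estimates at multiples of $N$. The bound on $\|f_n\|$ extends them to the remaining times.
\end{proof}

For $\xi\in X$, a lagrangian plane $U$ and $\rho,\kappa\in(0,1]$, a \emph{$(\xi,U;\rho,\kappa)$-disc} is a set
\[
\{\xi+f+g(f):f\in U,\ |f|\le\rho\},
\]
where $g$ is a $C^1$ map into $U^\perp$ with $|g(0)|\le\kappa\rho$ and $\|Dg\|\le\kappa$. We use three standard facts of Pesin theory \cite[Chapters 7 and 8]{BP07}.
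\begin{itemize}
\item[(P1)] \emph{Invariant manifolds.} If $\rho$ is small in terms of $R$ and $\kappa$, the local unstable manifold of an $R$-regular sequence contains a $(0,E_0^u;\rho,\kappa)$-disc. The same holds for the stable manifold and $E_0^s$.
\item[(P2)] \emph{Inclination.} Let $\kappa,\rho$ be small in terms of $R$, let $\kappa'>0$, and let $\rho'$ be small in terms of $R$ and $\kappa'$. Let $\tau$ be large in terms of all these. Suppose that the sequence and its shift by $\tau$ are $R$-regular, and that $\angle(U,E_0^s)\ge1/R$. Then every $(0,U;\rho,\kappa)$-disc has a piece which stays in the unit balls for $\tau$ steps and is mapped onto a $(0,E_\tau^u;\rho',\kappa')$-disc.
\item[(P3)] \emph{Absolute continuity.} On the set where $\lambda_m>0$, the weak stable and weak unstable laminations of the flow have absolutely continuous holonomies, and their conditional measures are equivalent to leaf volume.
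\end{itemize}
The first two come from the graph transform in Lyapunov charts. The third is usually stated for compact manifolds. Compactness enters its proof only through uniform $C^{1,\eta}$ bounds along orbits, and these hold on $\Sigma$.

If the shift by $\tau$ is $R$-regular, then $(A^\tau)^{-1}$ has norm at most $Re^{-\chi_0\tau}$ on $E_\tau^u$. The singular value decomposition then gives
\begin{equation}\label{Eu}
\operatorname{dist}\bigl(E_\tau^u,U(A^\tau)\bigr)\le CRe^{-\chi_0\tau}.
\end{equation}

\section{Steering Unstable Manifolds}\label{sec:steer}

An unstable manifold depends on the whole past of the orbit, so it is not independent of the potential ahead. We therefore construct paths along which \emph{every} disc of a given shape can be transported. That a set carried by a stochastic flow can be steered, by repeatedly selecting suitable points of it, is an idea from \cite{CSS99}.

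\begin{lemma}\label{lem:cover}
For $\delta_1>0$ there is a $\kappa>0$ with the following property. Let $\rho$ be small, let $\kappa'>0$, let $\rho'$ be small in terms of $\delta_1$ and $\kappa'$, and let the integer $\tau$ be large. Then for all $\xi$ and all lagrangian $U$ the following holds with probability at least $1-\delta_1$.

Every $(\xi,U;\rho,\kappa)$-disc has a piece which stays within distance $\tau$ of $\phi_t\xi$ for $t\le\tau$, and which $\phi_\tau$ maps onto a $\bigl(\phi_\tau\xi,U(D\phi_\tau(\xi));\rho',\kappa'\bigr)$-disc.
\end{lemma}

\begin{proof}
The unit time maps of $\phi$, centred on the orbit of $\xi$, are independent and identically distributed, with a law that does not depend on $\xi$. Extend them to negative times. By (L1) and Oseledets' theorem the sequence is $R$-regular with probability close to one if $R$ is large. Now use (L3), (P2) and \eqref{Eu}. The moment bounds of Proposition~\ref{prop:limit} control the non-integer times.
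\end{proof}

We say that $\xi$ \emph{covers} if the event of the lemma occurs.

Given $\kappa$ and $\rho$, a \emph{frame} is a pair $\ff=(\xi,U)$. An \emph{$\ff$-disc} is a $(\xi,U;2\rho,\kappa/10)$-disc, and $B(\ff)$ is the ball of radius $\kappa\rho/2$ around $\xi$. The constants leave room on both sides:
\begin{itemize}
\item[(F1)] An $\ff$-disc contains a $(\xi',U;\rho,\kappa)$-disc for every $\xi'\in B(\ff)$.
\item[(F2)] Any disc that is $C^1$-close to a $(\xi',U';3\rho,\kappa/100)$-disc contains an $\ff'$-disc for every frame $\ff'$ close to $(\xi',U')$.
\end{itemize}
Define the \emph{cell} $\cC:=\{|y|\le\tau^{3/2},\,|u|\le\tau^{1/2}\}$. From now on frames are taken from a finite net of frames centred in $\cC$. Its mesh is small enough for (F2) and depends only on $\kappa$ and $\rho$.

A \emph{track} is a sequence $x_i=(q_i,v_i)\in\Sigma$, $0\le i\le n$, with $n$ even and
\[
|q_{i+1}-q_i-\tau\ve^{-2}v_i|\le d,\qquad|v_{i+1}-v_i|\le\ve^2,\qquad\angle(v_i,v_0)\le\pi/6 .
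\]
Its $i$-th \emph{slab} is the open region between $q_i+v_0^\perp$ and $q_{i+1}+v_0^\perp$.

\begin{proposition}\label{prop:steer}
Let $\delta>0$. Choose $\delta_1$ small, $\kappa$ as in Lemma~\ref{lem:cover}, then $\rho$ small, then $\tau$ large, and then $E$ large. For every track, of whatever length, and every frame $\ff_0$, there is a random frame $\ff_n$, determined by the variables inside the slabs, such that the following holds with probability at least $1-\delta$.

The orbits through any $\ff_0$-disc in the chart at $x_0$ pass through all points of some $\ff_n$-disc in the chart at $x_n$.
\end{proposition}

\begin{proof}
$\bullet$ We first make one step with the limit flow. Let $\ff$ be a frame and let $b\in\bR^m$ with $|b|\le1$. Measure $t,y,u$ in the units $\tau,\tau^{3/2},\tau^{1/2}$. From any point of $\cC$ there is a cubic path $y(t)$ which stays in $|y|<2$ and ends at $(y,u)=(b,0)$. These paths form a compact family.

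Hence, by Lemma~\ref{lem:spread}, there is a $c_0>0$, depending only on $\Gamma(0)$, such that the following has probability tending to one as $\tau\to\infty$, uniformly in $\ff$ and $b$. More than a fraction $c_0$ of the points of $B(\ff)$ stay in $|y|<3$ and end within $1/2$ of $(b,0)$.

Apply Lemma~\ref{lem:cover} with $\rho'=3\rho$ and $\kappa'=\kappa/100$. By Markov's inequality, with probability at least $1-\delta_1/c_0$ the points which do not cover form a fraction less than $c_0$. So with probability at least $1-2\delta_1/c_0$ some point of $B(\ff)$ both covers and follows such a path. By (F1) it carries along a piece of every $\ff$-disc.

$\bullet$ Fix a unit vector $e'\perp v_0$. For $i+k$ even set $x_{i,k}:=(q_i+k\tau^{3/2}e',v_i)$. Let $\mathcal T_{i,k}$ be the part of the $i$-th slab within distance $4\tau^{3/2}$ of the line determined by $x_{i,k}$. Seen from the chart at $x_{i,k}+\tau$, the points $x_{i+1,k\pm1}$ have coordinates $(\pm\tau^{3/2}b,0)+\cO(1)$, where $b$ is the projection of $e'$ to $v_i^\perp$.

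By Proposition~\ref{prop:limit} we can couple $F^{x_{i,k}}$ with $\phi$ so that they are $C^1$-close with high probability. The pieces found above stay well inside the lateral boundary of $\mathcal T_{i,k}$. So the variables which are not inside $\mathcal T_{i,k}$ affect them only in two layers. By Remark~\ref{rem:layer} the closeness persists whatever the values of these variables, and it survives the change to the charts at $x_{i+1,k\pm1}$.

Now use (F2). For each frame $\ff$ we obtain an event of probability at least $1-5\delta_1/c_0$ and two frames $\ff^\pm$, all determined by the variables inside $\mathcal T_{i,k}$. On this event the image of every $\ff$-disc at $x_{i,k}$ contains $\ff^\pm$-discs at $x_{i+1,k\pm1}$.

$\bullet$ Give the site $(0,0)$ the frame $\ff_0$. If a site carries a frame and the corresponding event occurs, it passes $\ff^\pm$ to its two successors. A site which receives two frames keeps the first.

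The sets $\mathcal T_{i,k}$ and $\mathcal T_{i',k'}$ are disjoint if $i\ne i'$ or $|k-k'|\ge10$. So, given the earlier slabs, the events in one row are finitely dependent and have probability close to one. By \cite{LSS97} they dominate independent events whose probability tends to one as $\delta_1\to0$. Thus the sites which receive a frame contain the cluster of $(0,0)$ in an oriented site percolation with parameter close to one. By the contour argument \cite{Du84}, this cluster contains $(n,0)$ with probability at least $1-\delta$, uniformly in even $n$.

Let $\ff_n$ be the frame at $(n,0)$, or a fixed frame if there is none.
\end{proof}

\section{The Large Ergodic Component}\label{sec:erg}

\noindent\textbf{Strategy of proof.} Let $A\subseteq\hS$ be invariant. By following the unstable manifold of $x$, we can read off whether $(\omega,x)\in A$ from the potential in front of $x$. By time reversal we can also read it off from the potential behind $x$. These are independent, so the answer hardly depends on $\omega$. Curved tracks then show that it hardly depends on $x$.

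\medskip
We use Hopf's argument, in the form employed in \cite{RRTU11}.

\begin{lemma}\label{lem:hopf}
For almost every $(\omega,x)$ with $\lambda_m>0$ the following holds. Almost every $x'$ with $\lambda_m>0$ whose weak stable manifold meets the weak unstable manifold of $x$ transversally satisfies $\one_A(\omega,x')=\one_A(\omega,x)$.
\end{lemma}

\begin{proof}
The function $\one_A$ is almost everywhere a limit of Birkhoff averages of continuous functions on $\hS$. So there is an invariant set $G$ of full measure on which $\one_A$ is constant along weak stable and weak unstable manifolds. By (P3), for almost every $x$ the set $G$ contains $x$ and almost all of its weak unstable manifold. By (P3) again, the points whose weak stable manifolds cross that manifold transversally outside $G$ form a null set.
\end{proof}

Let $\nu$ be the uniform probability measure on the pairs $x=(q,v)$, $x'=(q',v')$ with $q,q'\in[0,1)^d$ and $\angle(v,v')\le\pi/6$. For a ball $B\subseteq X$ let $A(x',B)$ be the fraction of $B$, in the chart at $x'$, that belongs to $A$.

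Choose $\xi$ uniformly in a ball centred at $0$. By symmetry, the point with coordinates $\xi$ in the chart at $x'$ has on $\hS$ the law $d\beta\,dq\,dv$, normalized. This remains true if $x'$ is moved by a lattice vector depending on $(x,x')$. Consequently:
\begin{equation}\label{typical}
\parbox{.85\textwidth}{A set of measure $\delta'$ in $\hS$ occupies, on average, at most a fraction $C_B\delta'$ of any fixed ball $B$ in that chart.}
\end{equation}

\begin{proposition}\label{prop:transport}
For $\delta>0$ there are balls $B_1,\dots,B_M\subseteq X$ such that the following holds for all large $E$ and all $L>0$. There is a lattice translate $x''$ of $x'$, determined by $(x,x')$, which lies at depth at least $L$ in the half space
\[
H_x:=\{\tilde q:\langle\tilde q-q,v\rangle>0\}.
\]
There is also an index $i$, determined by $(x,x')$ and the variables inside $H_x$, such that for every invariant $A$
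\[
(\beta\otimes\nu)\bigl(|\one_A(\omega,x)-A(x'',B_i)|>1/4\bigr)\le\delta .
\]
\end{proposition}

\begin{proof}
We prove the bound $C\delta$ with an absolute constant $C$. Take $\delta_1\le\delta$ and $\kappa$ from Proposition~\ref{prop:steer}, and $R$ from Proposition~\ref{prop:reg}.

$\bullet$ Choose $\rho$ so small that also (P1) holds with the parameters $(4\rho,\kappa/200)$. Then choose a large integer $\tau_1$. With probability at least $1-2\delta$ the point $\Phi^{\tau_1/\ve^2}x$ is $R$-regular. By (P1), \eqref{Eu} and (F2), the weak unstable manifold of $x$ then contains an $\ff_0$-disc in the chart at $x_0:=x+\tau_1$, for every frame $\ff_0$ close to
\[
\bigl(F^x_{\tau_1}(0),\ U(DF^x_{\tau_1}(0))\bigr).
\]
Compute this pair after setting to zero all amplitudes which are not inside the slab between the two sections. By Remark~\ref{rem:layer}, and since almost surely $s_m(D\phi_{\tau_1}(0))>1$, this changes the pair by $o(1)$ in probability. Choose $\tau$ so large that its first component lies in $\cC$ with probability at least $1-\delta$. Let $\ff_0$ be the nearest frame of the net.

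$\bullet$ Let $B_1,\dots,B_M$ be the balls of the frames of the net. Take a track which starts at $x_0$, turns from $v$ to $v'$, continues straight, and ends at a lattice translate $x''$ of $x'$ of depth at least $L$. Its slabs are disjoint from the slab which determines $\ff_0$.

Proposition~\ref{prop:steer} gives a frame $\ff_n$, and we define $i$ by $B_i=B(\ff_n)$. With probability at least $1-C\delta$ the weak unstable manifold of $x$ contains an $\ff_n$-disc at $x''$.

$\bullet$ It remains to see that most points of $B_i$ have weak stable manifolds crossing this disc. Apply Proposition~\ref{prop:reg} with $\delta'\ll\delta/\sum_lC_{B_l}$, obtaining $R'$. Choose $\kappa'$ and then $\rho'$ small in terms of $R'$, and then a large integer $\tau_2$.

By \eqref{typical} and the invariance of $\mu$, with probability at least $1-\delta$ all the balls $B_l$ have the following property. Seven eighths of their points are mapped by $\Phi^{\tau_2/\ve^2}$ to $R'$-regular points.

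The flow $F^{x''}$ is independent of $\ff_n$ up to a layer. Couple it with $\phi$ and apply Lemma~\ref{lem:cover} with $\rho',\kappa',\tau_2$. With probability at least $1-9\delta_1$, seven eighths of the points of $B_i$ cover.

Let $\xi\in B_i$ have both properties. By (F1) and \eqref{Eu}, the image of the $\ff_n$-disc contains an $(F_{\tau_2}\xi,E^u;\rho'/2,3\kappa')$-disc, where $E^u$ is the unstable space at $F_{\tau_2}\xi$. The stable space makes an angle of at least $1/R'$ with $E^u$. So by (P1) the local stable manifold crosses this disc transversally. Such points $\xi$ make up three quarters of $B_i$, and Lemma~\ref{lem:hopf} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
Let $E\to\infty$, with arbitrary invariant sets $A=A_E$. We show that $\min(\mu(A),1-\mu(A))\to0$.

$\bullet$ \emph{Independence of $\omega$.} Fix $\delta$ and a large $E$. Approximate $A$ in measure by a set which depends only on $x$ and on the variables within a bounded distance of $q$. By \eqref{typical} this changes all the numbers $A(x'',B_l)$ arbitrarily little in probability, uniformly in $L$. For large $L$ the new numbers depend only on variables inside $H_x$.

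Round the number with index $i$ to $0$ or $1$, and fix a favourable $x'$ for each $x$. By Proposition~\ref{prop:transport} we get a function $Z_+$ of $x$ and the variables inside $H_x$ which agrees with $\one_A$ outside a set of measure $C\delta$.

Apply the same argument to the image of $A$ under the time reversal $(q,v)\mapsto(q,-v)$. This gives a function $Z_-$ of $x$ and the variables inside the opposite half space, with the same property.

Given $x$, the variables $Z_+$ and $Z_-$ are independent. So the probability that they differ is at least that of the less likely value of $Z_+$. As $\delta$ was arbitrary, there are $\bZ^d$-periodic functions $g=g_E:\Sigma\to\{0,1\}$ with
\begin{equation}\label{det}
\int|\one_A(\omega,x)-g(x)|\,d\mu\to0 .
\end{equation}

$\bullet$ \emph{Independence of $x$.} Fix $\delta$ again, together with the balls $B_l$. Let $\pi_l$ be the law of $\phi_t\xi$ for $\xi$ uniform in $B_l$. A single orbit of \eqref{limit} is gaussian. Its spreads in $y$ and $u$ are of order $t^{3/2}$ and $t^{1/2}$, while its means are $\cO(t)$ and $\cO(1)$. So we can fix $t$ such that the $\pi_l$ are within $1/20$ of each other in total variation.

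Let $g_0$ and $g_1$ denote $g$ in the charts at $x''$ and $x''+t$. Here we omit the factor $n_\omega$ from the definition of the charts, so that $g_0,g_1$ are not random. This changes $F^{x''}_t$ by $o(1)$ in $C^1$. By \eqref{det}, \eqref{typical} and the invariance of $A$,
\[
A(x'',B_l)=\frac1{|B_l|}\int_{B_l}g_0+o(1)=\frac1{|B_l|}\int_{F_t^{x''}B_l}g_1+o(1)
\qquad\text{in }L^1(\beta\otimes\nu).
\]
The middle integral does not depend on $\omega$. So the last term may be replaced by its $\beta$-expectation, which is $\int g_1\,d\pi_l+o(1)$ by Proposition~\ref{prop:limit}. Hence all $A(x'',B_l)$ are within $1/20+o(1)$ of $\int g_1\,d\pi_1$, a function of $x'$ alone.

Round this function to $\tilde g(x')\in\{0,1\}$. Proposition~\ref{prop:transport} gives
\[
\nu\bigl(g(x)\ne\tilde g(x')\bigr)\le\delta+o(1).
\]
The symmetric measure $\nu$ defines a reversible Markov chain. The values of $g$ at its times $0$ and $8$ differ with probability at most $8\delta+o(1)$. The eight step transition density is bounded below by a constant depending only on $d$. So $g$ is constant outside a set of measure $C\delta+o(1)$. With \eqref{det} this proves the claim.

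$\bullet$ \emph{The component.} Let $\delta<1/3$. For large $E$ every invariant set has measure at most $\delta$ or at least $1-\delta$. The sets of the first kind are closed under countable unions, so one of them has maximal measure. Its complement $\cE$ is ergodic, and $\mu(\cE)\ge1-\delta$. By Theorem~\ref{thm:chaos}, $\lambda_m>0$ on $\cE$.

$\bullet$ \emph{Delocalization.} Almost every half orbit in $\cE$ equidistributes with respect to the normalized restriction of $\mu$. A half orbit which is bounded in $\bR^d$ stays in the image of $\{\omega\}\times K$ for a compact $K\subseteq\Sigma$. This image is a closed null set of $\hS$. So almost every half orbit in $\cE$ is unbounded.

$\bullet$ \emph{Asymptotic velocity.} The time reversal of $\cE$ is also an ergodic component of measure greater than $1/2$, so it equals $\cE$. Hence $\int_\cE v\,d\mu=0$, and by Birkhoff's theorem $q(t)/t\to0$ almost everywhere on $\cE$. The speed is bounded above and below, so the same holds in physical time.
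\end{proof}

\end{document}
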